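\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amssymb,mathtools,enumerate}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{remark}[theorem]{Remark}
\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\C{\mathbb{C}}
\newcommand\eps{\varepsilon}

\begin{document}

\title[Nearly square cyclic quadrilaterals]{Nearly square cyclic quadrilaterals on arbitrary Jordan curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Toeplitz asked whether every Jordan curve passes through the four vertices of a square. The known positive results all restrict the curve, so that squares on approximating curves cannot shrink to a point. We show that for every Jordan curve and every $\eps>0$, some circle passes through four points of the curve that divide it into arcs whose angles are within $\eps$ of $\pi/2$. The analogous statement holds for rectangles of every aspect ratio. Thus, with no hypothesis on the curve, one of the four real equations that define a square can be solved exactly, and the other three simultaneously to any relative accuracy. We do not obtain an exact square.

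The proof combines a weighted form of the conserved integral of Karasev and Tao with a Riemann--Hilbert problem in which a moving quadrilateral is subject to dry friction.
\end{abstract}

\maketitle

\section{Introduction}

We say that a set $\Gamma\subset\C$ \emph{inscribes} a quadrilateral if it contains the images of the four vertices under an orientation-preserving similarity. A quadrilateral is \emph{cyclic} if its vertices lie on a circle. For $0<\theta<\pi$, the \emph{$\theta$-rectangle} is the cyclic quadrilateral with vertices $1,e^{i\theta},-1,-e^{i\theta}$; it is a square when $\theta=\pi/2$. The first part of the following conjecture is due to Toeplitz \cite{toeplitz}.

\begin{conjecture}[Square and rectangular peg problems]\label{peg}
Every Jordan curve inscribes a square. More generally, it inscribes the $\theta$-rectangle for every $0<\theta<\pi$.
\end{conjecture}

Here a \emph{Jordan curve} is the image of a continuous injective map $\R/\Z\to\C$. The older literature is surveyed in \cite{mat}. Much is known when the curve has some regularity:
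\begin{itemize}
\item Squares were found by Schnirelman \cite{sch} on sufficiently smooth curves, and by Stromquist \cite{strom} on locally monotone curves.
\item Tao \cite{tao} found squares on unions of two graphs with Lipschitz constant less than one, using a conserved area integral that also appears in work of Karasev \cite{karasev}. The periodic conjectures posed in \cite{tao} have since been settled \cite{hug,sadr,valerio}.
\item Greene and Lobb showed that smooth curves inscribe all rectangles \cite{gl1}, and indeed all cyclic quadrilaterals \cite{gl2}. They then used the action filtration in Floer homology to treat some rougher curves \cite{gl3,gl4}.
\item Asano and Ike \cite{ai1} proved Conjecture \ref{peg} for curves along which $y\,dx$ has a continuous primitive, in a suitable limiting sense. This class contains the rectifiable curves, the curves of finite $p$-variation for $p<2$, and the boundaries of H\"older domains \cite{ai2,lipan}.
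\end{itemize}
For arbitrary Jordan curves, the known theorems do not prescribe the shape:
\begin{itemize}
\item Vaughan (see \cite{meyerson}) proved that some rectangle is inscribed, and Schwartz \cite{schwartz} that all but at most four points of the curve are vertices of such rectangles. Fung \cite{fung} found uncountably many rhombi.
\item Greene and Lobb \cite{gl5} proved that a curve of diameter $2R$ enclosing area $A$ inscribes the $\theta$-rectangle for a set of $\theta$ of measure at least $A/R^2$.
\end{itemize}

One might expect that smoothing the curve would at least produce quadrilaterals close to a square. It does not, because the squares on the smoothed curve may be far smaller than its distance from the original one. The symplectic methods exclude tiny rectangles by showing that their action is close to an integer multiple of the enclosed area. For a general curve this reasoning breaks down, since a tight spiral in an arbitrarily small disc can carry any value of $\int y\,dx$.

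In this paper we get around the spirals, at the price of letting the vertices slide slightly along their circumscribed circle.

\begin{theorem}[Cyclic approximations to rectangles]\label{main}
Let $\Gamma$ be any Jordan curve, let $0<\theta_0<\pi$, and let $\eps>0$. Then there are $c\in\C$, $\zeta\in\C\setminus\{0\}$ and angles $\phi_2,\phi_3,\phi_4$, within $\eps$ of $\theta_0,\pi,\pi+\theta_0$ respectively, such that the four points
$$c+\zeta,\qquad c+\zeta e^{i\phi_2},\qquad c+\zeta e^{i\phi_3},\qquad c+\zeta e^{i\phi_4}$$
are distinct and lie on $\Gamma$.
\end{theorem}

In other words, the similarity classes of the cyclic quadrilaterals inscribed in a Jordan curve always have every rectangle in their closure. Letting $\eps\to0$ and using compactness, we obtain a restriction on possible counterexamples.

\begin{corollary}\label{cor}
If a Jordan curve does not inscribe the $\theta_0$-rectangle, then it contains the vertices of a sequence of cyclic quadrilaterals whose diameters tend to zero and whose shapes tend to the $\theta_0$-rectangle.
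\end{corollary}

The corollary contains the rectangular peg theorem for $C^1$ curves, on which small quadrilaterals are nearly collinear. It also shows that a counterexample to the conjecture of Toeplitz inscribes infinitesimal squares in the sense of \cite[\S4]{tao}.

Theorem \ref{main} is proved in Section \ref{final-sec}. We move a cyclic quadrilateral through the plane, joining its vertices to a smoothed curve by four holomorphic or antiholomorphic strips. Its shape starts as the degenerate rectangle with $\theta=0$, stays near the $\theta_0$-rectangle for a long time, and ends at $\theta=\pi$. If the theorem fails, the quadrilateral is tiny at some intermediate time. We then measure areas with a weight that vanishes near it, which removes the spirals. The areas swept before and after this time are both positive, but they should be $n$ and $1-n$ times the weighted area inside the curve for some integer $n$. This is absurd.

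The difficulty is that the weighted integral is not conserved. Its error is governed by the total motion of the circumscribed circle, and this motion is not bounded by the energy of the strips. The main new device is to let the shape depend on the solution, so that it resists the motion of the circle as dry friction would. This bounds the total motion, and a pigeonhole argument over scales then makes the error small.

The use of the interval $0\le\theta\le\pi$, and of an action lying strictly between $0$ and the enclosed area, comes from \cite{gl3,ai1}. The existence proof for the strips follows the method of Gromov \cite{gromov}, with a boundary condition that turns through a loop as in Seidel's construction \cite{seidel}. No Floer homology is needed.

\section{Notation}

We write $\langle z,z'\rangle\coloneqq\operatorname{Re}(z\overline{z'})$, and use the same notation for the product inner product on $\C\times\R$. The open disc with centre $y$ and radius $r$ is $B(y,r)$, and $|U|$ is the area of $U$. A dot denotes differentiation in $t$.

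We fix $\Gamma,\theta_0,\eps$ as in Theorem \ref{main}, and a constant $\kappa$ to be chosen in Section \ref{int-sec}. The notations $X\lesssim Y$ and $X=O(Y)$ allow constants that depend on these data and on fixed cutoff functions, but on nothing else.

Parameterise $\Gamma$ anticlockwise by the boundary values of a Riemann map. Restricting that map to slightly smaller circles gives smooth anticlockwise Jordan curves $\gamma\colon\R/\Z\to\C$ that converge uniformly to this parameterisation. The phrase ``$\gamma$ is close to $\Gamma$'' refers to these curves. We write $\Omega$ for the region enclosed by $\gamma$, and $A\coloneqq|\Omega|$. The parameterisation of $\Gamma$ and its inverse are uniformly continuous, which gives the following facts.
\begin{enumerate}[(A)]
\item There are a disc $D_0$ and a number $d_0>0$ such that, for $\gamma$ close enough to $\Gamma$, we have $D_0\subset\Omega$, $A\lesssim1$, $|\gamma|\lesssim1$, and $|\gamma(x+\frac12)-\gamma(x)|\ge d_0$ for all $x$.
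\item For each $r>0$ there is $0<\omega(r)\le r$ with the following property. If $\gamma$ is close enough to $\Gamma$ (depending on $r$), then any two points of $\gamma$ in a disc $B(y,\omega(r))$ are joined by a subarc of $\gamma$ inside $B(y,r)$.
\end{enumerate}

\section{A weighted conserved integral}\label{int-sec}

Given angles $0=\phi_1\le\phi_2\le\phi_3\le\phi_4\le2\pi$, put
$$I\coloneqq[\phi_1,\phi_2]\cup[\phi_3,\phi_4],\qquad n(\phi)\coloneqq\left(e^{i\phi},\tfrac12\right),\qquad v\coloneqq\int_I n(\phi)\,d\phi\in\C\times\R.$$
We call $v$ the \emph{shape}. For $0\le\theta\le\pi$, the angles $(0,\theta,\pi,\pi+\theta)$ have shape $(0,\theta)$.

The derivative of $v$ in $\phi_j$ is $(-1)^jn(\phi_j)$. Three distinct points of a circle are never collinear, so $v$ is a smooth coordinate near the $\theta_0$-rectangle. Put $v_0\coloneqq(0,\theta_0)$. Fix $\kappa>0$ so small that this coordinate chart covers the ball $|v-v_0|\le2\kappa$, and so that on this ball the points $e^{i\phi_j}$ are distinct and the angles are within $\eps$ of those of the $\theta_0$-rectangle. We only use shapes in this ball and shapes $(0,\theta)$ with $0\le\theta\le\pi$. For these we define
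$$V_v\coloneqq\{(c+\zeta e^{i\phi_j})_{j=1}^4: c,\zeta\in\C\}\subset\C^4.$$
Since $e^{i\phi_1}\neq e^{i\phi_3}$ and $e^{i\phi_2}\ne e^{i\phi_4}$, the space $V_v$ is a graph $(z_2,z_4)=M_v(z_1,z_3)$ with $M_v\in GL_2(\C)$.

To prove Theorem \ref{main}, it is enough to derive a contradiction from the following assumption.

\begin{hypothesis}\label{hyp}
If $|v-v_0|\le\kappa$, then no element of $V_v$ with $\zeta\ne0$ has all four entries in $\Gamma$.
\end{hypothesis}

Let $\mu$ be a smooth $1$-form on $\C$, with $d\mu=w\,dx\wedge dy$. Given a smooth path $t\mapsto(c,\zeta,v)$, let $G(t)$ be the integral of $\mu$ along the two arcs $\{c+\zeta e^{i\phi}:\phi\in I\}$, and let $a_w(t)$ be the integral of $w$ over $B(c,|\zeta|)$. We measure the motion of the circle by
$$P\coloneqq\left(\overline\zeta\,\dot c,\ \frac{d}{dt}|\zeta|^2\right)\in\C\times\R.$$

\begin{lemma}[Weighted integral of motion]\label{conserv}
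With $z_j\coloneqq c+\zeta e^{i\phi_j}$, we have
\begin{align*}
\sum_{j=1}^4(-1)^j\mu(\dot z_j)&=\dot G-\int_I w(c+\zeta e^{i\phi})\langle P,n(\phi)\rangle\,d\phi,\\
\dot a_w&=\int_0^{2\pi}w(c+\zeta e^{i\phi})\langle P,n(\phi)\rangle\,d\phi.
\end{align*}
\end{lemma}

\begin{proof}
The Jacobian of the map $(t,\phi)\mapsto c+\zeta e^{i\phi}$ is
$$\operatorname{Im}\left(\overline{(\dot c+\dot\zeta e^{i\phi})}\,i\zeta e^{i\phi}\right)=\langle P,n(\phi)\rangle.$$
Apply Stokes' theorem to the surfaces swept out by the two arcs and by the whole circle.
\end{proof}

When $w=1$ and $v=(0,\pi/2)$, the right-hand side of the first identity is a total derivative. This is the conservation law of \cite[\S3]{tao}.

\section{Strips with friction}

Let $T$ be a positive integer. Let $\Theta\colon\R\to[0,\pi]$ be a smooth function that equals $0$ for $t\le-4$, $\theta_0$ for $-3\le t\le T+4$, and $\pi$ for $t\ge T+5$. On the two remaining open intervals we require $\dot\Theta>0$, with profiles that do not depend on $T$.

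Fix a smooth $\chi\ge0$, supported in $(-1,1)$ and equal to $1$ on $[-\frac14,\frac14]$, whose integer translates $\chi_m(t)\coloneqq\chi(t-m)$ sum to $1$. Given $b_1,\dots,b_T\in\C\times\R$ with $|b_m|<2\kappa$, set
$$v(t)\coloneqq(0,\Theta(t))+\sum_{m=1}^T\chi_m(t)b_m.$$

\begin{definition}[Strips]\label{strip}
Let $\gamma$ be a smooth anticlockwise Jordan curve. A \emph{strip} consists of $b_1,\dots,b_T$ and a smooth map $u=(z_1,\dots,z_4)\colon\R\times[0,1]\to\C^4$, with finite Dirichlet integral, such that:
\begin{enumerate}[(i)]
\item $z_1,z_3$ are holomorphic and $z_2,z_4$ are antiholomorphic in $t+is$.
\item $u(t,0)\in V_{v(t)}$. This defines $c(t)$, $\zeta(t)$, and hence $P(t)$.
\item $z_j(t,1)=\gamma(x_j(t))$ for continuous functions $x_j\colon\R\to\R$.
\item $(x_1,x_2,x_3,x_4)$ tends to $(1,0,\frac12,\frac12)$ as $t\to-\infty$, and to $(x+\frac12,x,x,x+\frac12)$ for some $x\in\R$ as $t\to+\infty$.
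\item (Friction) For $1\le m\le T$,
$$b_m=-\kappa\frac{J_m}{\sqrt{|J_m|^2+T^{-2}}},\qquad\text{where } J_m\coloneqq\int_\R\chi_mP\,dt.$$
\end{enumerate}
\end{definition}

For $t\le-4$, condition (ii) says that $z_1=z_2$ and $z_3=z_4$ on $s=0$. So $z_1(t,s)$ and $z_2(t,-s)$ join to form a holomorphic function on $\{t<-4,\ |s|\le1\}$ with boundary values in $\gamma$, and so do $z_3(t,s)$ and $z_4(t,-s)$. For $t\ge T+5$ the same happens with the pairs $(z_3,z_2)$ and $(z_1,z_4)$. We call these four functions the \emph{ends} of the strip.

In the coordinate $e^{\pm\pi(t+is)/2}$, each end is defined on a half-disc with one boundary point removed. It extends smoothly over that point by removal of singularities \cite[Ch.~4]{ms}. In particular $u$ converges exponentially as $t\to\pm\infty$.

For a weight $w$ and an interval $K\subset\R$, define
$$E_w(K)\coloneqq\sum_{j=1}^4\int_K\int_0^1w(z_j)|\partial_tz_j|^2\,ds\,dt$$
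and
$$R_w(t)\coloneqq\int_0^{2\pi}\left(1_I(\phi)-\frac{\Theta}{\pi}\right)w(c+\zeta e^{i\phi})\langle P,n(\phi)\rangle\,d\phi.$$
Note that $R_w$ vanishes outside $[-4,T+5]$.

\begin{lemma}[Energy identity]\label{energy}
Let $u$ obey \textup{(i)--(iv)}, and let $d\mu=w\,dx\wedge dy$. Suppose that each endpoint of $K$ is either infinite, or is a time $t$ at which the disc $B(c,|\zeta|)$ and the four curves $z_j(t,\cdot)$ lie in a disc on which $\mu$ vanishes. Then
\begin{equation}\label{en-id}
E_w(K)+\frac1\pi\int_K\dot\Theta\,a_w\,dt=\sum_{j=1}^4(-1)^j\int_K\mu(\partial_tz_j(t,1))\,dt+\int_KR_w\,dt.
\end{equation}
When $K=\R$, the sum over $j$ equals $\int_\Omega w$.
\end{lemma}

\begin{proof}
By (i) and Stokes' theorem,
$$E_w(K)=\sum_j(-1)^j\int_K\left[\mu(\partial_tz_j(t,1))-\mu(\partial_tz_j(t,0))\right]dt,$$
since the vertical sides contribute nothing. By Lemma \ref{conserv},
$$-\sum_j(-1)^j\mu(\partial_tz_j(t,0))=\frac{d}{dt}\left(\frac\Theta\pi a_w-G\right)-\frac{\dot\Theta}\pi a_w+R_w.$$
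The quantity $\frac\Theta\pi a_w-G$ vanishes when $\Theta\in\{0,\pi\}$, and also at any finite endpoint of $K$. This gives \eqref{en-id}. Finally, (iv) shows that the four boundary paths, taken with the signs $(-1)^j$, form a loop that goes once around $\gamma$.
\end{proof}

For $w=1$ we have $R_1=\sum_m\chi_m\langle b_m,P\rangle$, so that
\begin{equation}\label{en-1}
E_1(\R)+\int_\R\dot\Theta|\zeta|^2\,dt=A+\sum_{m=1}^T\langle b_m,J_m\rangle.
\end{equation}
By (v), $\langle b_m,J_m\rangle\le0$ and $\langle b_m,J_m\rangle\le-\kappa(|J_m|-T^{-1})$. Every strip therefore obeys
\begin{equation}\label{budget}
E_1(\R)\le A,\qquad\sum_{m=1}^T|J_m|\le\frac A\kappa+1.
\end{equation}
The second bound is the purpose of the friction. Unlike a bound deduced from the energy alone, it does not grow with $T$.

\section{Existence of strips}\label{exist-sec}

\begin{proposition}\label{exist}
A strip exists for every smooth anticlockwise Jordan curve $\gamma$ and every $T$.
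\end{proposition}

We use three standard facts about the Cauchy--Riemann equation; see \cite[Ch.~4, Apps.~B and C]{ms}.
\begin{enumerate}[(a)]
\item Suppose that $u$ obeys (i) on $Q=[t_0-2,t_0+2]\times[0,1]$, and that $(z_2,z_4)=M(t)(z_1,z_3)+h(t)$ on $s=0$. Here $M^{\pm1}$ are complex matrices with given $C^\infty$ bounds. This boundary condition is totally real, and on $[t_0-1,t_0+1]\times[0,\frac12]$ one has
$$\|u\|_{C^k}\le C_k\left(\|u\|_{L^2(Q)}+\|h\|_{C^{k+1}}\right).$$
\item Consider holomorphic functions on a half-disc with bounded Dirichlet integral, whose values on the diameter lie in smooth Jordan curves converging smoothly to $\gamma$. A subsequence converges smoothly on compact sets away from finitely many points of the diameter. At each such point a non-constant holomorphic disc with boundary in $\gamma$ bubbles off. This disc covers $\Omega$, so at least $A$ of the area is lost there.
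\item On the disc, consider $\overline\partial\colon W^{1,p}\to L^p$, $p>2$, acting on functions whose boundary values lie in a line field of Maslov index $k\ge0$. This operator is onto and its kernel has real dimension $k+1$. A non-zero element of the kernel has at most $k$ boundary zeros.
\end{enumerate}

\begin{proof}[Proof of Proposition \ref{exist}]
Consider the tuples $(b_1,\dots,b_T,u)$ obeying (ii)--(iv), where $u$ is of class $W^{1,p}$ for some $p>2$, and the half-disc coordinates are used at the ends. They form a connected Banach manifold. Each $J_m$ is a smooth function on it, because $\int\chi_m\overline\zeta\dot c\,dt$ is a bounded real-bilinear form on $H^{1/2}$ traces.

The boundary conditions are totally real, so (i) and (v) define a Fredholm section, and its zeros are smooth. We will see below that its index is zero. A Fredholm section of index zero with compact zero set has a degree modulo $2$, which is invariant under homotopies with compact zero set \cite{smale}. We use the homotopy that first decreases the constant $\kappa$ in (v) to zero, and then deforms $\gamma$ through smooth Jordan curves to $x\mapsto e^{2\pi ix}$. It suffices to check compactness and to show that the final degree is odd.

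\emph{Compactness.} Take a sequence of solutions along the homotopy. We may assume that the curves and the $b_m$ converge, with $|b_m|\le\kappa$. Throughout the homotopy $\langle b_m,J_m\rangle\le0$, so \eqref{en-1} gives
\begin{equation}\label{en-2}
E_1(\R)+\int_\R\dot\Theta|\zeta|^2\,dt\le A.
\end{equation}
Together with (iii), this bounds $u$ locally in $L^2$. By (a) and (b), a subsequence converges smoothly, including at the four ends, unless a bubble forms.

Suppose that a bubble forms. By \eqref{en-2} there is exactly one, the limit has zero energy, and in the limit $\zeta=0$ wherever $\dot\Theta>0$. Hence all four components converge, away from the bubble point, to the same constant. On at least one of the sides $t=\pm\infty$, neither of the two points at infinity is the bubble point. By (iv), the values at those two points have the form $\gamma(x)$ and $\gamma(x+\frac12)$. These cannot converge to the same limit, so no bubble forms.

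\emph{The unit circle.} At the end of the homotopy, (v) reads $b_m=0$, and we may discard these variables. The remaining problem is invariant under the involution
$$(z_1,z_2,z_3,z_4)\mapsto(-z_3,-z_4,-z_1,-z_2),$$
which acts on the lifts by $(x_1,x_2,x_3,x_4)\mapsto(x_3+\frac12,x_4-\frac12,x_1-\frac12,x_2+\frac12)$.

Let $h$ be the bounded holomorphic function on $\R\times[0,1]$ with $\operatorname{Im}h=-\Theta/2$ on $s=0$ and $\operatorname{Re}h=0$ on $s=1$. Its imaginary part is obtained by solving the Dirichlet problem on $\R\times[0,2]$ with data $-\Theta/2$ on both sides. The function $h$ tends to $0$ and to $-i\pi/2$ as $t\to-\infty$ and $t\to+\infty$ respectively. Hence
$$u^0\coloneqq(e^h,e^{\overline h},-e^h,-e^{\overline h})$$
is a solution fixed by the involution, with $x=\frac14$ in (iv).

For any fixed solution, the functions $(z_1e^{-h})(t,s)$ and $(z_2e^{-\overline h})(t,-s)$ join to a holomorphic function on $\R\times[-1,1]$, which is conformally a disc. It has modulus one on the boundary. By (iv) it has boundary degree zero and equals $1$ at $t=-\infty$, so it is identically $1$. Thus $u^0$ is the only fixed solution.

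The linearisation at $u^0$ splits into two parts under the involution.
\begin{itemize}
\item Invariant variations have the form $(\xi_1,\xi_2,-\xi_1,-\xi_2)$. After division by $e^h$ and $e^{\overline h}$, the functions $\xi_1,\xi_2$ join to a function on the disc with imaginary boundary values. The Maslov index is $0$, and (iv) requires the function to vanish at $t=-\infty$.
\item Anti-invariant variations have the form $(\xi_1,\xi_2,\xi_1,\xi_2)$. Condition (ii) says that $\xi_1=\xi_2$ on $s=0$, so these join to a function on the disc. Its boundary values lie in the lines $ie^{\overline{h(t,1)}}\R$ on the lower edge and $ie^{h(t,1)}\R$ on the upper edge. These lines turn through a total angle $\pi$, so the Maslov index is $1$. Condition (iv) requires the function to vanish at both $t=\pm\infty$.
\end{itemize}
By (c), both parts are isomorphisms. So the index is zero and $u^0$ is a regular zero. The other zeros form a compact set, on a neighbourhood of which the involution acts freely, and so they contribute an even number to the degree. The degree is therefore odd.
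\end{proof}

\section{Local estimates}

From now on $\gamma$ is close to $\Gamma$ and $u$ is a strip. By \eqref{budget}, (iii) and the estimate (a),
\begin{equation}\label{rough}
|\zeta|+|\dot c|+|\dot\zeta|\lesssim1
\end{equation}
for all $t$. For $1\le m\le T$ put
$$e_m\coloneqq E_1([m-3,m+3]),\qquad\rho_m\coloneqq\max_{|t-m|\le1}|\zeta(t)|.$$
Then \eqref{budget} gives
\begin{equation}\label{sum}
\sum_{m=1}^T(|J_m|+e_m)\lesssim1.
\end{equation}

\begin{lemma}[Speed is controlled by energy]\label{speed}
For $|t-m|\le1$ we have $|\dot c|+|\dot\zeta|+\rho_m|\dot v|\lesssim\sqrt{e_m}$.
\end{lemma}

\begin{proof}
Put $b_l\coloneqq0$ for $l\notin\{1,\dots,T\}$, and $\Delta\coloneqq\max_{|l-m|\le2}|b_l-b_m|$. Let $\overline u$ be the mean of $u$ over $[m-3,m+3]\times[0,1]$. By the Poincar\'e and trace inequalities, $u-\overline u$ is $O(\sqrt{e_m})$ in $L^2$, both on this rectangle and on its lower edge.

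For $|l-m|\le2$ we have $v(t)=v_0+b_l$ on $[l-\frac14,l+\frac14]$. Hence $\overline u$ is within $O(\sqrt{e_m})$ of each of the spaces $V_{v_0+b_l}$. Let $u_*$ be the point of $V_{v_0+b_m}$ nearest to $\overline u$, with parameters $c_*,\zeta_*$.

Near $v_0$, the shape of a non-degenerate element of $V_v$ is a smooth function of the ratios $(z_j-z_1)/(z_3-z_1)$. Consequently the distance from $u_*$ to $V_{v_0+b_l}$ is $\gtrsim|\zeta_*||b_l-b_m|$, and so
$$|\zeta_*|\Delta\lesssim\sqrt{e_m}.$$

Every $V_v$ contains $(1,1,1,1)$. Therefore $u-u_*$ obeys the boundary condition in (a) on $[m-2,m+2]$, with $M=M_{v(t)}$ and $\|h\|_{C^2}\lesssim|\zeta_*|\Delta$. It follows that $u(\cdot,0)-u_*$ is $O(\sqrt{e_m})$ in $C^1([m-1,m+1])$. Now use
$$\zeta=\frac{z_1-z_3}{1-e^{i\phi_3}},\qquad c=z_1-\zeta,\qquad|\dot v|\lesssim\Delta\lesssim1.$$
These give first $\rho_m\lesssim|\zeta_*|+\sqrt{e_m}$, then $\rho_m|\dot v|\lesssim\sqrt{e_m}$, and then the bounds on $\dot\zeta$ and $\dot c$.
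\end{proof}

By averaging and the Cauchy--Schwarz inequality, for each $m$ we can choose a time $t_m\in[m-\frac14,m+\frac14]$ at which the four curves $z_j(t_m,\cdot)$ have length $O(\sqrt{e_m})$. The next lemma is the only place where Hypothesis \ref{hyp} is used.

\begin{lemma}[Large quadrilaterals need energy]\label{gap}
For each $\delta>0$ there is $\eta(\delta)>0$ with the following property. If $\gamma$ is close enough to $\Gamma$ (depending on $\delta$) and $\rho_m\ge\delta$, then $e_m\ge\eta(\delta)^2$.
\end{lemma}

\begin{proof}
By Hypothesis \ref{hyp} and compactness, there is $\eta'>0$ such that every element of $V_v$ with $|v-v_0|\le\kappa$ and $|\zeta|\ge\delta/2$ has an entry at distance at least $\eta'$ from $\Gamma$. Note that $|v(t_m)-v_0|\le\kappa$ by (v). If $e_m$ is small enough, Lemma \ref{speed} gives $|\zeta(t_m)|\ge\delta/2$. But each $z_j(t_m,0)$ is within $O(\sqrt{e_m})$ of $\gamma$. This is a contradiction when $e_m$ is small and $\gamma$ is close to $\Gamma$.
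\end{proof}

\section{Proof of the main theorem}\label{final-sec}

Fix a smooth function $w_0\colon[0,\infty)\to[0,1]$ that vanishes on $[0,1]$ and equals $1$ on $[2,\infty)$. We use the weights
$$w(z)\coloneqq w_0(|z-y|/r),$$
where $y\in\C$ and $r>0$. Each has a rotationally symmetric primitive $\mu$, with $d\mu=w\,dx\wedge dy$, that vanishes on $B(y,r)$.

\begin{lemma}[Each side has a definite cost]\label{ends}
There is $c_0>0$, depending only on the fixed data, such that the following holds for $\gamma$ close enough to $\Gamma$. For all $y$ and all $r\le c_0$, and for both $K=(-\infty,-3]$ and $K=[T+4,\infty)$,
$$E_w(K)+\frac1\pi\int_K\dot\Theta\,a_w\,dt\ge c_0.$$
\end{lemma}

\begin{proof}
We treat $K=(-\infty,-3]$; the other case is the same. Choose $r_0$ with $2r_0<d_0$ and $2\pi r_0^2<|D_0|$. Suppose that the inequality fails for a small $c_0$.

By averaging, we can find $t'\in[-5,-4]$, $t''\in[-4,-3]$ and $s'\in[0,1]$ with two properties. First, $a_w(t'')\lesssim c_0$. Second, each $z_j$ maps the three segments
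$$\{t'\}\times[0,1],\qquad\{t''\}\times[0,1],\qquad[t',t'']\times\{s'\}$$
to curves with $\int\sqrt w\,|dz|\lesssim\sqrt{c_0}$. Since $w=1$ outside $B(y,2r)$, these curves have diameter $O(\sqrt{c_0})$, and $|\zeta(t'')|\lesssim\sqrt{c_0}$. So for small $c_0$, all four curves $z_j(t',\cdot)$ lie in $B(c(t''),\omega(r_0))$. Let $B$ be the closed concentric disc of radius $r_0$.

At $t=-\infty$ the two ends take the values $\gamma(0)$ and $\gamma(\frac12)$. By (A), one of these lies outside $B$. Let $f$ be the corresponding end, restricted to $t\le t'$. Its boundary curve consists of a path in $\gamma$ and a path in $B(c(t''),\omega(r_0))$. By (B), the second path is homotopic in $B$ to a subarc of $\gamma$. The argument principle then gives an integer $N\ge0$ such that $f$ takes each value in $\Omega\setminus B$ exactly $N$ times, and takes no value outside $\overline\Omega\cup B$.

If $N=0$, the open mapping theorem forces $f$ to take all its values in $B$, contrary to the choice of $f$. Hence $f$ covers $\Omega\setminus B$, and
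$$E_w(K)\ge|D_0|-\pi r_0^2-4\pi r^2.$$
This exceeds $c_0$ when $c_0$ is small, a contradiction.
\end{proof}

We next estimate the error term in \eqref{en-id}. Let $\overline w(t)$ be the mean of $w(c+\zeta e^{i\phi})$ over $\phi$, and put
$$F(t)\coloneqq\int_0^{2\pi}\left(1_I(\phi)-\frac\Theta\pi\right)\left(w(c+\zeta e^{i\phi})-\overline w\right)n(\phi)\,d\phi.$$
Since $\int_0^{2\pi}(1_I-\frac\Theta\pi)n\,d\phi=\sum_m\chi_mb_m$, we have
\begin{equation}\label{split}
R_w=\sum_{m=1}^T\chi_m\langle\overline wb_m+F,P\rangle+\Big(1-\sum_{m=1}^T\chi_m\Big)\langle F,P\rangle.
\end{equation}

The set of $\phi$ for which $c+\zeta e^{i\phi}\in B(y,2r)$ has measure $O(\min(1,r/|\zeta|))$, and $|\nabla w|\lesssim1/r$. Therefore
\begin{equation}\label{size}
|1-\overline w|+|F|\lesssim\frac r{|\zeta|},\qquad|F|\lesssim\min\left(1,\frac{|\zeta|}r\right).
\end{equation}
For the same reasons, for almost every $t\in[0,T+1]$,
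\begin{equation}\label{deriv}
|\dot{\overline w}|+|\dot F|\lesssim\frac{|\dot c|+|\dot\zeta|}{\max(r,|\zeta|)}+\min\left(1,\frac{|\zeta|}r\right)|\dot v|.
\end{equation}
We also have $|P|\lesssim|\zeta|(|\dot c|+|\dot\zeta|)$. The last term of \eqref{split} is supported in $[-4,1]\cup[T,T+5]$, and is $O(r)$ by \eqref{rough} and \eqref{size}. The other terms obey one-sided bounds.

\begin{lemma}[Error in one block]\label{block}
Let $R_m\coloneqq\int_\R\chi_m\langle\overline wb_m+F,P\rangle\,dt$. Then
$$R_m\le O(r\sqrt{e_m})\qquad\text{and}\qquad R_m\le O\left(\min\left(1,\frac{\rho_m}r\right)(|J_m|+e_m)\right).$$
\end{lemma}

\begin{proof}
By Lemma \ref{speed}, $|P|\lesssim|\zeta|\sqrt{e_m}$ on the support of $\chi_m$. The first estimate in \eqref{size} then gives $R_m=\langle b_m,J_m\rangle+O(r\sqrt{e_m})$. The first claim follows, as $\langle b_m,J_m\rangle\le0$.

For the second claim, let $\sigma$ be the oscillation of $(\overline w,F)$ on $[m-1,m+1]$. Freezing $\overline w$ and $F$ at $t=m$ gives
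$$R_m=\overline w(m)\langle b_m,J_m\rangle+\langle F(m),J_m\rangle+O(\sigma\rho_m\sqrt{e_m}).$$
The first term is non-positive, and the second is acceptable by \eqref{size}. For the third term there are three cases.
\begin{itemize}
\item If $\rho_m\le r$, then \eqref{deriv} and Lemma \ref{speed} give $\sigma\lesssim\sqrt{e_m}/r$. The term is $O(e_m\rho_m/r)$.
\item If $\rho_m>r$ and $|\zeta|\ge\rho_m/2$ throughout $[m-1,m+1]$, they give $\sigma\lesssim\sqrt{e_m}/\rho_m$. The term is $O(e_m)$.
\item If $\rho_m>r$ and $|\zeta|<\rho_m/2$ somewhere in $[m-1,m+1]$, then $\rho_m\lesssim\sqrt{e_m}$ by Lemma \ref{speed}. As $\sigma\lesssim1$, the term is again $O(e_m)$.\qedhere
\end{itemize}
\end{proof}

We can now prove Theorem \ref{main}. Assume Hypothesis \ref{hyp}, and let $L$ be a large integer. The implied constants below do not depend on $L$. Starting from $\delta_1\coloneqq\min(c_0,1/L)$, define scales recursively by
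$$r_k\coloneqq\min(\delta_k,\eta(\delta_k)/L),\qquad\delta_{k+1}\coloneqq r_k/2\qquad(1\le k\le L).$$
Put $\delta_*\coloneqq\omega(r_L)/2$. Choose $T$ large depending on all these numbers. Then choose $\gamma$ so close to $\Gamma$ that (A) and Lemma \ref{ends} hold, (B) holds for $r=r_L$, and Lemma \ref{gap} holds for $\delta_1,\dots,\delta_L,\delta_*$. Let $u$ be a strip provided by Proposition \ref{exist}.

\emph{Choice of the centre.} By \eqref{sum} there is $m_0$ with $e_{m_0}\lesssim1/T$. As $T$ is large, Lemma \ref{gap} shows that $\rho_{m_0}<\delta_*$. Put $\tau\coloneqq t_{m_0}$ and $y\coloneqq c(\tau)$. Again because $T$ is large, the disc $B(c(\tau),|\zeta(\tau)|)$ and the four curves $z_j(\tau,\cdot)$ all lie in $B(y,2\delta_*)=B(y,\omega(r_L))$.

\emph{Choice of the scale.} Put
$$S_k\coloneqq\sum_{m:\ \rho_m<\delta_k}\min\left(1,\frac{\rho_m}{r_k}\right)(|J_m|+e_m).$$
Since $r_{k+1}\le\delta_{k+1}=r_k/2$, for any $\rho\ge0$ we have
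$$\sum_{k:\ \delta_k>\rho}\min(1,\rho/r_k)\le2.$$
Hence $\sum_{k=1}^LS_k\lesssim1$ by \eqref{sum}, and we can fix $k$ with $S_k\lesssim1/L$. Let $w$ be the weight with centre $y$ and radius $r=r_k$.

\emph{The error is small.} Let $K$ be $(-\infty,\tau]$ or $[\tau,\infty)$. We integrate \eqref{split} over $K$. Near $\tau$ only $\chi_{m_0}$ is non-zero, so this is the only block that is cut. It contributes $O(\rho_{m_0}\sqrt{e_{m_0}})=O(1/L)$. The last term of \eqref{split} contributes $O(r_k)=O(1/L)$.

The blocks with $\rho_m<\delta_k$ contribute at most $O(S_k)=O(1/L)$, by the second bound of Lemma \ref{block}. For the blocks with $\rho_m\ge\delta_k$, Lemma \ref{gap} gives
$$r_k\sqrt{e_m}\le\frac{r_k}{\eta(\delta_k)}e_m\le\frac{e_m}L.$$
By the first bound of Lemma \ref{block} and by \eqref{sum}, these also contribute at most $O(1/L)$. So for $L$ large enough,
\begin{equation}\label{small}
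\int_KR_w\,dt<c_0
\end{equation}
for both choices of $K$.

\emph{Integrality.} Put $A_w\coloneqq\int_\Omega w\ge0$. Lemma \ref{energy} applies to both intervals $K$, since $\mu$ vanishes on $B(y,r_k)$.

For $K=(-\infty,\tau]$, the sum over $j$ in \eqref{en-id} is the integral of $\mu$ along two paths in $\gamma$. One runs from $z_1(\tau,1)$ to $z_2(\tau,1)$, and the other from $z_3(\tau,1)$ to $z_4(\tau,1)$. By (B), each can be closed up by a subarc of $\gamma$ inside $B(y,r_L)$, where $\mu=0$. The sum therefore equals $NA_w$ for some integer $N$. By the last assertion of Lemma \ref{energy}, the corresponding sum for $K=[\tau,\infty)$ is $(1-N)A_w$.

For both intervals, the left-hand side of \eqref{en-id} is at least $c_0$ by Lemma \ref{ends}. Comparing with \eqref{small}, we obtain
$$NA_w>0\qquad\text{and}\qquad(1-N)A_w>0.$$
No integer $N$ satisfies both inequalities. Hypothesis \ref{hyp} is therefore false, and Theorem \ref{main} follows.

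\begin{remark}
The argument falls short of Conjecture \ref{peg} at an identifiable point. The friction has one real component, which acts on the radius of the circle and changes only the angle $\theta$. It also has one complex component, which acts on the centre and takes us out of the class of rectangles. If the sum of the moduli of the complex components of the $J_m$ could be bounded by other means, the same proof would give exact rectangles for a dense set of $\theta$. We do not know how to do this for a general Jordan curve.
\end{remark}

\end{document}
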